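\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=15.75cm,totalheight=22.275cm]{geometry}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{boettcher}{B\"ottcher's theorem for connected Julia sets}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{remark}
\newtheorem*{claimone}{Claim 1}
\newtheorem*{claimtwo}{Claim 2}
\newtheorem*{claimthree}{Claim 3}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\An}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
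\renewcommand{\phi}{\varphi}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}

\title[A B\"ottcher theorem for H\'enon maps]{A B\"ottcher theorem for dissipative H\'enon maps\\ with connected Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A polynomial with connected Julia set has exactly one external ray at each angle. For a complex H\'enon map with connected Julia set, Bedford and Smillie constructed external rays, together with a \emph{B\"ottcher map} $\Phi$ from the union of these rays to the complex solenoid. They left open whether $\Phi$ is injective, even for hyperbolic maps.

We prove that $\Phi$ is a homeomorphism for every dissipative H\'enon map with connected Julia set. No hyperbolicity is assumed, and the modulus of the Jacobian may be arbitrarily close to one.
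\end{abstract}

\maketitle

\section{Introduction}
Let $P$ be a monic polynomial of degree $d\geq 2$. Near infinity, its \emph{B\"ottcher function} conjugates $P$ to $z\mapsto z^d$. The combinatorial theory of polynomials \cite{DH} starts from the following global statement.

\begin{boettcher}
If the Julia set of $P$ is connected, then the B\"ottcher function extends to a conformal isomorphism from the basin of infinity onto $\{|z|>1\}$.
\end{boettcher}

Thus each angle is carried by exactly one external ray, and questions about the Julia set become questions about angles.

We prove the corresponding theorem in two variables. A \emph{H\'enon map} is a finite composition $f$ of maps $(x,y)\mapsto (y,P_j(y)-a_jx)$, where $P_j$ is monic of degree at least two and $a_j\neq 0$. Every polynomial automorphism of $\C^2$ of positive entropy is conjugate to such a map \cite{FM}. We write $d$ for the degree of $f$ and $b$ for its constant Jacobian; $f$ is \emph{dissipative} if $|b|<1$. Let $K^+$ and $K^-$ be the sets of points with bounded forward and backward orbit, and put
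\[ U^\pm=\C^2\setminus K^\pm,\qquad J^\pm=\partial K^\pm,\qquad K=K^+\cap K^-,\qquad J=J^+\cap J^-. \]
The set $J$ is the \emph{Julia set}, and $J^-_+=J^-\cap U^+$ takes the place of the basin of infinity.

Suppose that $|b|\leq1$ and that $J$ is connected. Bedford and Smillie \cite{BS6} showed that the B\"ottcher function $\phi^+$ of Hubbard and Oberste-Vorth \cite{HO} then extends continuously to $J^-_+$, with $\phi^+\circ f=(\phi^+)^d$. So each $p\in J^-_+$ has an \emph{address}
\[ \Phi(p)=\bigl(\phi^+(f^n(p))\bigr)_{n\in\Z}\ \in\ \Sigma=\{(z_n)_{n\in\Z}\colon |z_n|>1,\ z_{n+1}=z_n^d\} \]
in the \emph{complex solenoid} $\Sigma$, and $\Phi$ semiconjugates $f$ to the shift. They also showed that $J^-_+$ is laminated by Riemann surfaces, and that $\Phi$ maps each leaf biholomorphically onto a leaf of $\Sigma$. This leaves the question whether different leaves can have the same image.

\begin{thm}[B\"ottcher theorem for H\'enon maps]\label{thm:main}
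Let $f$ be a dissipative H\'enon map with connected Julia set. Then $\Phi\colon J^-_+\to\Sigma$ is a homeomorphism.
\end{thm}

The earlier results on this question concern hyperbolic maps. For these, Bedford and Smillie \cite{BS7} proved that $\Phi$ is a finite covering. They did not determine its degree, but obtained a conjugacy to the shift by replacing $\Phi$ with a suitable root. Mummert \cite{Mu} proved that the degree is constant in holomorphic families of hyperbolic maps, and that it equals one for those obtained by deforming a hyperbolic polynomial. Without hyperbolicity, Dujardin and Lyubich \cite{DL} showed that $J^-_+$ moves holomorphically in families of maps with connected Julia set.

\subsection*{External rays}
An \emph{external ray} is a maximal curve in a leaf of $J^-_+$ along which $\arg\phi^+$ is constant. Its angle is the sequence of the arguments of $\phi^+\circ f^n$, $n\in\Z$, measured in full turns. The following statements are read off from $\Sigma$.

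\begin{cor}[Rays and transversals]\label{cor:rays}
Let $f$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}[(a)]
\item Every sequence $(\theta_n)_{n\in\Z}$ in $\R/\Z$ with $\theta_{n+1}=d\theta_n$ is the angle of exactly one external ray. In particular, $f^n$ fixes exactly $d^n-1$ rays for each $n\geq1$.
\item Each level set of $\phi^+$ in $J^-_+$ is a Cantor set, on which the monodromy of the lamination is conjugate to the $d$-adic adding machine.
\item Any two such maps of equal degree are topologically conjugate on their sets $J^-_+$, by a map that is holomorphic on leaves.
\end{enumerate}
\end{cor}

Maps with $|b|>1$ are covered by passing to the inverse. Our proof does not apply when $|b|=1$, but no volume-preserving H\'enon map with connected Julia set is known; see \cite{Du}.

\subsection*{Fibres and their action}
A \emph{fibre} is the set of all points that share an address. We first show that each fibre is a limit of discs associated to finite parts of its address, and hence is connected. (Sets of points with a common address are treated in this manner for entire functions in \cite{BR}.) The main task is to exclude fibres that are non-degenerate continua.

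For this we use the \emph{action} of a path, which is the integral of $x\,dy$ with a correction that makes it scale exactly by $b$ under $f$. We show that the action varies too slowly along a fibre. Backward iterates of a non-degenerate fibre therefore accumulate on continua along which the action vanishes, and these carry a measure of positive entropy. For such a measure, we find a quadrilateral of stable and unstable arcs whose area is much larger than the action around its boundary. This contradicts Stokes' theorem. The last step adapts the familiar argument that the stable and unstable directions of a contact flow are not jointly integrable; compare \cite{KB}.

\subsection*{Structure of the paper}
Section~\ref{sec:slices} recalls the results of Bedford and Smillie that we use, and introduces slices transverse to the lamination. In Section~\ref{sec:connected} we prove that fibres are connected. Section~\ref{sec:packing} bounds the sizes of disjoint continua in a slice, and Section~\ref{sec:action} turns this into a bound for the action. The invariant measure is constructed in Section~\ref{sec:measure} and ruled out in Section~\ref{sec:entropy}, where we complete the proof.

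\subsection*{Notation and preliminaries}
We write $D(z,s)$ for an open Euclidean disc, $\D_s=D(0,s)$, $\D=\D_1$ and $\HH=\{\re w>0\}$. The letters $C$ and $c$ denote positive constants that may change from line to line. From now on, $f$ is a dissipative H\'enon map with connected Julia set, and $\beta>0$ is defined by $|b|=d^{-\beta}$.

The following facts are standard \cite{BS1,FM,FS,HO}. The Green functions $G^\pm=\lim d^{-n}\log^+\|f^{\pm n}\|$ are continuous and plurisubharmonic. They vanish exactly on $K^\pm$, are pluriharmonic on $U^\pm$, and satisfy $G^\pm\circ f=d^{\pm1}G^\pm$. The sets $\{G^+\leq t,\ G^-\leq t\}$ are compact. There is $\alpha\in(0,1]$ such that $G^-$ is $\alpha$-H\"older on compact sets. As $f$ is dissipative, $J^-=K^-$.

For large $R$, the set $V^+=\{|y|>\max(|x|,R)\}$ is forward invariant. On it, $\phi^+$ is holomorphic, $\log|\phi^+|=G^+$, $\phi^+=y+O(1)$, and $(x,\phi^+)$ is a system of coordinates. We have $x/y\to0$ at infinity both in $K^-$ and in $f(V^+)$. Likewise, there is a holomorphic function $\phi^-$ with $\log|\phi^-|=G^-$, defined near all points of $K^+$ where $G^-$ is large.

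\section{Slices and fibres}\label{sec:slices}
We use two results from \cite{BS6}.

\begin{thm}[Bedford and Smillie]\label{thm:BS}\mbox{}
\begin{enumerate}[(a)]
\item The function $\phi^+$ extends continuously to $J^-_+$, with $\phi^+\circ f=(\phi^+)^d$. The set $J^-_+$ is a disjoint union of leaves. Each leaf is the image of an injective holomorphic map $L\colon\HH\to\C^2$ with $\phi^+(L(w))=e^w$, which is unique up to translation of $w$ by $2\pi i\Z$.\label{item:leaves}
\item There is no injective holomorphic immersion $\psi\colon\HH\to J^+\cap U^-$ with $G^-(\psi(\zeta))=\re\zeta$ such that, for every $j\in\Z$, the sets $\psi(\HH)$ and $f^j(\psi(\HH))$ are equal or disjoint.\label{item:nostable}
\end{enumerate}
\end{thm}

Part~\ref{item:leaves} is contained in \cite[Theorems 0.2, 2.1 and 4.1]{BS6}. A map as in~\ref{item:nostable} would satisfy condition $(\dagger)$ of \cite[\S2]{BS6} for $f^{-1}$. Then $f$ would be stably connected \cite[Theorems 2.1 and 0.1]{BS6}, which a dissipative map never is \cite[Corollary 7.4]{BS6}.

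Fix a large number $r_0$ and put $\HH_0=\{\re w>r_0\}$. For $(w,z)\in\HH_0\times\D_3$, let $\Psi_w(z)=\Psi(w,z)$ be the point of $V^+$ at which $\phi^+=e^w$ and $x=ze^w/4$. Then $\Psi$ is a local biholomorphism, and it is injective up to the period $2\pi i$ in $w$. We call $\Psi_w$ the \emph{slice over $w$}, and set
\[ u_w=G^-\circ\Psi_w,\qquad X_w=\{z\in\D_3\colon u_w(z)=0\}. \]
We choose $r_0$ so large that, for all $w\in\HH_0$, the slice contains every point of $J^-_+$ with $\phi^+=e^w$, and
\begin{equation}\label{eqn:slices}
X_w\subset\D,\qquad f(\Psi_w(\D_3))\subset\Psi_{dw}(\D).
\end{equation}
A fibre on which $\phi^+=e^w$ is identified with a compact subset of $X_w$, and called a \emph{fibre over $w$}. Observe that $f$ and $f^{-1}$ map fibres onto fibres.

Given $z\in X_w$, there is a unique $L$ as in Theorem~\ref{thm:BS} with $L(w)=\Psi_w(z)$. Following these leaves defines a holomorphic motion of the sets $X_w$ over $\HH_0$. Let the points of $\C\setminus\D$ stay fixed, and extend the motion to all of $\C$ by S{\l}odkowski's theorem \cite{Sl}. We write $h_{w,w'}\colon\C\to\C$ for the resulting homeomorphism from parameter $w$ to parameter $w'$.

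\begin{obs}[Properties of the motion]\label{obs:motion}\mbox{}
\begin{enumerate}[(a)]
\item The map $h_{w,w'}$ is the identity outside $\D$. It is quasiconformal, and its dilatation tends to one as the hyperbolic distance from $w$ to $w'$ tends to zero.
\item If $z\in\D_3\setminus X_w$, then $w'\mapsto u_{w'}(h_{w,w'}(z))$ is positive and harmonic on $\HH_0$.
\item The map $h_{w,w'}$ takes fibres over $w$ onto fibres over $w'$.
\end{enumerate}
\end{obs}
Here (a) is the $\lambda$-lemma, and (b) holds because $G^-$ is pluriharmonic on $U^-$. For (c), note that $\phi^+(f^n(L(w')))=\phi^+(f^n(L(w)))\exp(d^n(w'-w))$ for all $n\in\Z$, by the functional equation and continuity.

Finally, we put $r=r_0+2$ and $\RR=\{r\leq\re w\leq dr,\ |\im w|\leq\pi\}$. Any fibre can be carried homeomorphically, by an iterate of $f$ and the motion, to a fibre over a point of $\RR$ with real part $r$.

\section{Fibres are connected}\label{sec:connected}
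If $g$ is positive and harmonic on $\HH_0$, then by the Herglotz formula
\begin{equation}\label{eqn:herglotz}
g(r_0+\zeta)=a\re\zeta+\int_\R\re\frac1{\zeta-is}\,d\omega(s)\qquad(\zeta\in\HH),
\end{equation}
where $a\geq0$ and $\omega$ is a positive measure. In particular, $t\,g(r_0+t+i\theta)$ is a non-decreasing function of $t>0$, for each real $\theta$. For the functions that concern us, it is unbounded.

\begin{lem}[Slow decay of the Green function]\label{lem:decay}
Let $\gamma\colon\HH_0\to U^-$ be holomorphic with $G^+(\gamma(w))=\re w$, and let $g=G^-\circ\gamma$. Then $t\,g(r_0+t+i\theta)\to\infty$ as $t\to\infty$.
\end{lem}
\begin{proof}
We may assume that $\theta=0$. If the claim fails, then $a=0$ in~\eqref{eqn:herglotz}, and $\omega$ has finite mass $M>0$. By dominated convergence, $d^ng(d^nw)\to M\re(1/w)$, locally boundedly on $\HH$. So the maps $w\mapsto f^{-n}(\gamma(d^nw))$ are locally bounded, and a subsequence converges to a map $\gamma_\infty\colon\HH\to\C^2$ with
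\[ G^+(\gamma_\infty(w))=\re w,\qquad G^-(\gamma_\infty(w))=M\re(1/w). \]
We rescale a second time, setting $\psi_n(\zeta)=f^{-n}(\gamma_\infty(i\sqrt M+d^{-n}\zeta))$. Then
\begin{equation}\label{eqn:psin}
G^+(\psi_n(\zeta))=d^{-2n}\re\zeta,\qquad G^-(\psi_n(\zeta))\to\re\zeta
\end{equation}
locally uniformly. A subsequence therefore converges to a map $\psi\colon\HH\to J^+\cap U^-$ with $G^-(\psi(\zeta))=\re\zeta$. This identity shows that $\psi$ is an immersion.

Let $j\in\Z$ and $\tilde\psi(\zeta)=f^j(\psi(d^j\zeta))$, so that $G^-(\tilde\psi(\zeta))=\re\zeta$. Suppose that $\psi(\zeta_1)=\tilde\psi(\zeta_2)$. The map $\psi(\zeta)-\tilde\psi(\zeta')$ is a limit of maps $\psi_n(\zeta)-f^j(\psi_{n'}(d^j\zeta'))$ with $n'-n\to\infty$. Comparing the values of $G^+$ in~\eqref{eqn:psin}, we see that these eventually have no zeros in any given compact subset of $\HH^2$. Isolated zeros of holomorphic maps from $\HH^2$ to $\C^2$ persist under perturbation, so $(\zeta_1,\zeta_2)$ is not isolated. Hence the two germs of smooth curves coincide. The change of parameter between them preserves real parts, and thus $\tilde\psi(\zeta)=\psi(\zeta+\zeta_1-\zeta_2)$ on $\HH$. So $\psi(\HH)$ and $f^j(\psi(\HH))$ are equal or disjoint.

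The case $j=0$ shows that, if $\psi$ is not injective, then it has a period $iT\neq0$. For each $n\geq0$, the map $\zeta\mapsto f^n(\psi(d^n\zeta))$ then has period $iT/d^n$. For large $\re\zeta$, its composition with $\phi^-$ has modulus $|e^\zeta|$, and so is a multiple of $e^\zeta$. Thus $T/d^n\in2\pi\Z$ for all $n$, which is absurd. So $\psi$ is injective, contrary to Theorem~\ref{thm:BS}~\ref{item:nostable}.
\end{proof}

\begin{prop}[Connectedness of fibres]\label{prop:connected}
Every fibre is connected.
\end{prop}
\begin{proof}
Let $F$ be a fibre over $w$, where $\re w=r$. Put $w_n=w+(d^n-1)r$ and $F_n=h_{w,w_n}(F)$. The image of the fibre $F_n$ under $f^{-n}$ is a fibre over some $w_n'$ with real part $r$. By~\eqref{eqn:slices}, we have $f^n(\Psi_{w_n'}(\overline\D))=\Psi_{w_n}(E_n)$ for a closed topological disc $E_n$ with $F_n\subset E_n\subset\overline\D$. On $E_n$ we have $u_{w_n}\leq Cd^{-n}$.

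The continua $h_{w_n,w}(E_n)$ contain $F$. Let $E$ be the Hausdorff limit of a subsequence; it is a continuum containing $F$. Write $w(t)=r_0+t+i\im w$. By the monotonicity noted after~\eqref{eqn:herglotz}, each $z\in h_{w_n,w}(E_n)$ satisfies
\[ t\,u_{w(t)}(h_{w,w(t)}(z))\leq Cr\qquad\text{for }0<t\leq d^nr-r_0. \]
So each $z\in E$ satisfies this for all $t>0$, and Lemma~\ref{lem:decay} gives $E\subset X_w$. Each coordinate of $\Phi$ is continuous and takes only finitely many values on $\Psi_w(X_w)$. Hence $\Phi$ is constant on $\Psi_w(E)$, and $F=E$.
\end{proof}

\section{Continua in slices}\label{sec:packing}
Dissipation makes the sublevel sets of $G^-$ small. The motion transfers this to each slice.

\begin{lem}[Size of sublevel sets]\label{lem:volume}
For every $\eps>0$ there is $C$ with the following property. If $w\in\RR$, $0<t\leq1$, and $\{z\in\D_2\colon u_w(z)\leq t\}$ contains $N$ disjoint discs of radius $\delta$, then
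\[ N\leq C\,t^{2\beta}\delta^{-2-\eps}. \]
\end{lem}
\begin{proof}
By Observation~\ref{obs:motion} and Harnack's inequality, there is $\rho\in(0,1)$ such that, whenever $w\in\RR$ and $|w'-w|<\rho$, the map $h_{w,w'}$ is $(1+\eps/2)$-quasiconformal and $u_{w'}\circ h_{w,w'}\leq2u_w$. By the H\"older continuity of quasiconformal maps, the image of each of our discs contains a disc of radius $c\delta^{1+\eps/2}$. Integrating over $w'$ and applying $\Psi$, we see that the set $\{G^+\leq dr+1,\ G^-\leq2t\}$ has volume at least $cN\delta^{2+\eps}$.

Choose $n\geq0$ with $d^{-n-1}<t\leq d^{-n}$. Then $f^{-n}$ maps this set into a fixed compact set, and multiplies volume by $|b|^{-2n}$. So its volume is at most $C|b|^{2n}\leq Ct^{2\beta}$.
\end{proof}

Put $\vartheta=2\beta/3$. Taking $N=\eps=1$, we obtain a constant $C_0$ such that, for $w\in\RR$ and $0<t\leq1$,
\begin{equation}\label{eqn:nodisc}
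\{z\in\D_2\colon u_w(z)\leq t\}\quad\text{contains no disc of radius }C_0t^\vartheta.
\end{equation}

The next lemma is an estimate of Denjoy--Carleman--Ahlfors type, which we use twice. A continuum \emph{crosses} an annulus if it lies in its closure and meets both boundary circles.

\begin{lem}[Crossing continua]\label{lem:channels}
Let $\An=\{1<|z|<5\}$, and let $u\colon\overline\An\to[0,1]$ be continuous and subharmonic in $\An$. Let $A_1,\dots,A_N$ be disjoint continua that cross $\An$ and on which $u=0$. Call the components of $\An\setminus\bigcup A_j$ \emph{channels}, and say that a channel $U$ \emph{borders} $A_j$ if $\partial U\cap\An$ meets $A_j$. There are absolute constants $\kappa$ and $C$ such that the following hold.
\begin{enumerate}[(a)]
\item Let $U$ be a channel, $z\in U$, and $D=D(z,n\kappa\rho)\subset\An$, where $n\geq1$ is an integer. If $U\cap D$ contains no disc of radius $\rho$, then $u(z)\leq2^{-n}\sup_{U\cap D}u$.\label{item:decay}
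\item If each $A_j$ is bordered by a channel containing a point $z$ with $2\leq|z|\leq4$ and $u(z)\geq t$, then $N\leq C\log^2(2/t)$.\label{item:count}
\end{enumerate}
\end{lem}
\begin{proof}
The function $v$ that equals $u$ on $U$ and zero elsewhere is subharmonic in $\An$. If $z'\in U$ and $D(z',2\rho)\subset D$, then $D(z',\rho)$ meets some $A_j$, and this continuum leaves $D(z',2\rho)$. By Beurling's projection theorem, $v(z')\leq(1-c)\sup_{D(z',2\rho)}v$ for an absolute constant $c$. Iterating this proves~\ref{item:decay}.

By~\ref{item:decay} with $D=D(z,1)$, each channel in~\ref{item:count} contains a disc of radius $c/\log(2/t)$. So there are at most $C\log^2(2/t)$ such channels. It remains to note that a channel borders at most two of the $A_j$. Otherwise three of the continua could be joined, by arcs that meet only at their ends, to a point of the channel, to $0$ and to $\infty$. Thickening the continua would give a planar embedding of the complete bipartite graph $K_{3,3}$.
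\end{proof}

\begin{prop}[Packing of continua]\label{prop:packing}
There are $\lambda\in(1,2)$ and $C$ such that
\[ \sum_j(\diam A_j)^\lambda\leq C \]
for every $w\in\RR$ and every family of disjoint continua $A_j\subset X_w$.
\end{prop}
\begin{proof}
Let $\delta$ be small and $z_0\in X_w$. We first show that at most $C\log^2(1/\delta)$ disjoint continua in $X_w$ can cross the annulus $\{\delta<|z-z_0|<5\delta\}$. On this annulus $u_w\leq1$. If there are at least two continua, then each is bordered by a channel $U$ that meets the circle $|z-z_0|=3\delta$. For $0<s\leq\delta$, let $U(s)$ be the set of points of $U$ within distance $s$ of this circle. It has non-empty interior, so $t=\sup_{U(\delta)}u_w$ is positive.

Put $\ell_i=\kappa C_0(2^{-i}t)^\vartheta$, and suppose that $\sum_{i\geq0}\ell_i<\delta$. By~\eqref{eqn:nodisc}, Lemma~\ref{lem:channels}~\ref{item:decay} and induction,
\[ u_w\leq2^{-i}t\quad\text{on }U(\delta-\ell_0-\dots-\ell_{i-1}) \]
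for all $i$. Then $u_w$ vanishes on an open set, contrary to~\eqref{eqn:nodisc}. So $\delta\leq\sum\ell_i=Ct^\vartheta$. Lemma~\ref{lem:channels}~\ref{item:count} now gives the asserted bound.

Next choose a maximal $\delta$-separated subset of $X_w$. The discs of radius $\delta/2$ about its points are disjoint and lie in $\{u_w\leq C\delta^\alpha\}$. By Lemma~\ref{lem:volume} with $\eps=\alpha\beta$, there are at most $C\delta^{\alpha\beta-2}$ of them. Every continuum in $X_w$ of diameter greater than $10\delta$ has a subcontinuum that crosses the annulus about one of these points. So at most $C\delta^{\alpha\beta-2}\log^2(1/\delta)$ of the $A_j$ have diameter greater than $10\delta$. Any $\lambda\in(1,2)$ with $\lambda>2-\alpha\beta$ will do.
\end{proof}

\section{The action}\label{sec:action}
Since $f^*(dx\wedge dy)=b\,dx\wedge dy$, there is a polynomial $S$ with $f^*(x\,dy)=b\,x\,dy+dS$. The series
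\[ \sigma(p)=\sum_{k\geq1}b^{k-1}S(f^{-k}(p)) \]
defines a continuous function on $K^-$ with $\sigma\circ f=b\sigma+S$. For $p,q\in K$ we have $|\sigma(p)-\sigma(q)|\leq C\sum_k|b|^k\min(1,C^k|p-q|)$. So $\sigma$ is H\"older on $K$, with some exponent $\alpha'\in(0,1]$.

\begin{defn}[Action]
Let $\gamma$ be a piecewise smooth path in $\C^2$ from $p\in K^-$ to $q\in K^-$. Its \emph{action} is
\[ I(\gamma)=\int_\gamma x\,dy-\sigma(q)+\sigma(p). \]
If $\psi$ is a holomorphic map from a disc or half-plane to $\C^2$, and $a,a'\in\psi^{-1}(K^-)$, then $I_\psi(a,a')$ denotes the action of the image of any path from $a$ to $a'$. For $A\subset\psi^{-1}(K^-)$, we set $\osc_\psi A=\sup_{a,a'\in A}|I_\psi(a,a')|$.
\end{defn}

The action is additive under concatenation, equals $\oint x\,dy$ on closed paths, and satisfies
\begin{equation}\label{eqn:scaling}
I(f\circ\gamma)=b\,I(\gamma).
\end{equation}

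\begin{lem}[Action in sublevel sets]\label{lem:action}
For every $T>0$ there is $C$ with the following property. Let $0<t\leq T$, and let $\psi\colon\Omega\to\{G^+\leq T,\ G^-\leq t\}$ be holomorphic on a bounded plane domain. Let $\gamma$ be a path of hyperbolic length $\ell$ in $\Omega$ with endpoints in $\psi^{-1}(K^-)$. Then
\[ |I(\psi\circ\gamma)|\leq Ct^\beta(1+\ell). \]
In particular, the action vanishes along holomorphic discs that lie in $K^-$.
\end{lem}
\begin{proof}
Choose $n\geq0$ with $T/d<d^nt\leq T$. Then $f^{-n}\circ\psi$ takes values in a fixed compact set. By the Schwarz lemma, the path $f^{-n}\circ\psi\circ\gamma$ has Euclidean length at most $C\ell$, and hence its action has modulus at most $C(1+\ell)$. Now apply~\eqref{eqn:scaling}. For the final claim, let $t\to0$.
\end{proof}

\begin{prop}[Variation of the action along a fibre]\label{prop:variation}
Let $\lambda$ be as in Proposition~\ref{prop:packing}. There is $C$ such that
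\[ \sum_j(\osc_{\Psi_w}A_j)^\lambda\leq C \]
whenever $\re w=r$ and the $A_j$ are disjoint subcontinua of one fibre over $w$.
\end{prop}
\begin{proof}
Let $M_N$ be the supremum of the $\ell^\lambda$-norm of $(\osc_{\Psi_w}A_j)_j$ over all such $w$, all fibres and all families with $N$ members. It is finite by Lemma~\ref{lem:action}.

Consider one such family, where we may assume that $w\in\RR$. Put $w'=w+(d-1)r$. For $a,a'\in A_j$ and $\xi\in[w,w']$, write $a(\xi)=h_{w,\xi}(a)$ and $a'(\xi)=h_{w,\xi}(a')$. Apply Stokes' theorem to the image under $\Psi$ of the surface swept out by the segments $\{\xi\}\times[a(\xi),a'(\xi)]$. Two of its sides lie in leaves, and have action zero. Moreover, $\Psi^*(dx\wedge dy)$ is a bounded multiple of $dw\wedge dz$ on $\RR\times\overline\D$. Hence
\[ \osc_{\Psi_w}A_j\leq\osc_{\Psi_{w'}}h_{w,w'}(A_j)+C\int_{[w,w']}\diam h_{w,\xi}(A_j)\,|d\xi|. \]
By Minkowski's inequality and Proposition~\ref{prop:packing}, the integrals have $\ell^\lambda$-norm at most $C$.

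The continua $h_{w,w'}(A_j)$ lie in one fibre over $w'$. So their images under $f^{-1}$ lie in one fibre, over some $w''$ with real part $r$. By~\eqref{eqn:slices} and~\eqref{eqn:scaling}, the first terms on the right have $\ell^\lambda$-norm at most $|b|M_N$. Thus $M_N\leq|b|M_N+C$, with $C$ independent of $N$.
\end{proof}

\section{From fibres to invariant measures}\label{sec:measure}
For an integer $B\geq1$, let $\NN_B$ be the family of holomorphic maps $\psi\colon\D\to\{G^+\leq d,\ G^-\leq d\}$ such that $G^-\circ\psi$ has a zero in $\overline{\D_{1/8}}$ and is at least $d^{-B}$ somewhere in $\overline{\D_{3/4}}$. This is a compact family of non-constant maps. So there is $V=V(B)$ such that no $\psi\in\NN_B$ takes a value at more than $V$ points of $\overline{\D_{1/8}}$. Compactness then also gives the following.

\begin{obs}[Preimages of small balls]\label{obs:valence}
For every $\eta>0$ there is $\delta>0$ such that, for every $\psi\in\NN_B$, the preimage in $\overline{\D_{1/8}}$ of any ball of radius $\delta$ can be covered by $V$ discs of radius $\eta$.
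\end{obs}

\begin{defn}[Points on continua of zero action]
Let $Y_B$ be the set of points $\psi(a)$, where $\psi\in\NN_B$, $\psi(\D)\subset K^+$, $|a|\leq1/8$, and $a$ belongs to a continuum $\Gamma\subset\overline{\D_{1/2}}\cap\psi^{-1}(K^-)$ that meets $\partial\D_{1/2}$ and has $\osc_\psi\Gamma=0$.
\end{defn}
All these conditions pass to limits, so $Y_B$ is a compact subset of $K$.

\begin{thm}[Non-degenerate fibres produce entropy]\label{thm:measure}
If $\Phi$ is not injective, then there are $B$ and an ergodic invariant probability measure $\nu$ on $K$, of positive entropy, with $\nu(Y_B)>0$.
\end{thm}

For the rest of this section, let $F$ be a fibre with more than one point, over some $w\in\RR$ with $\re w=r$. By Proposition~\ref{prop:connected}, $F$ is a continuum. Its projection to a suitable line is a non-degenerate interval. Lifting length by a Borel section, we obtain a probability measure $m$ on $F$ with
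\begin{equation}\label{eqn:frostman}
m(D(z,s))\leq Cs\qquad\text{for all $z$ and $s$.}
\end{equation}

\subsection*{Scales and times}
Let $Q$ be a half-open dyadic square of side $2^{-k}$ that meets $F$, where $k$ is large. Let $z_Q$ be its centre and $D_Q=D(z_Q,8\cdot2^{-k})$. Define the integer $n(Q)$ and the map $\psi_Q$ by
\[ d^{-n(Q)}<\sup_{D_Q}u_w\leq d^{1-n(Q)},\qquad \psi_Q(\zeta)=f^{-n(Q)}\bigl(\Psi_w(z_Q+8\cdot2^{-k}\zeta)\bigr). \]
For large $k$, the map $\psi_Q$ takes $\D$ into $\{G^+\leq d,\ G^-\leq d\}$. For $z\in F$, let $Q_k(z)$ be the square of side $2^{-k}$ that contains $z$, and put $n_k(z)=n(Q_k(z))$. The discs $D_{Q_k(z)}$ are nested, so $n_k(z)$ is non-decreasing in $k$. There are positive integers $C_1$ and $C_2$ such that, for all $z\in F$ and large $k$,
\begin{equation}\label{eqn:times}
n_k(z)\leq C_1k,\qquad n_{k+C_2}(z)>n_k(z).
\end{equation}
The first inequality follows from~\eqref{eqn:nodisc}. The second holds because the functions $G^-\circ\psi_Q$ are equicontinuous on $\D_{3/4}$ and vanish at the point corresponding to $z$.

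We call $k$ a \emph{$B$-regular scale} for $z$ if $n_{k+1}(z)-n_k(z)\leq B$. In that case $\psi_{Q_k(z)}\in\NN_B$. By~\eqref{eqn:times}, at most $C_1k/B$ of the scales below $k$ fail to be $B$-regular.

\begin{lem}[Regular scales approach $Y_B$]\label{lem:approach}
There is a Borel set $F'\subset F$ with $m(F')>0$ and the following property. For every $B$,
\[ \dist\bigl(f^{-n_k(z)}(\Psi_w(z)),Y_B\bigr)\to0\qquad\text{as }k\to\infty, \]
uniformly over those $z\in F'$ for which $k$ is $B$-regular.
\end{lem}
\begin{proof}
Since $\lambda<2$, there is $\eps>0$ with $\lambda(\frac12+2\eps)\leq1-\eps$. Call a square $Q$ of side $2^{-k}$ \emph{exceptional} if
\begin{enumerate}[(i)]
\item $|b|^{n(Q)}<2^{-k(1/2+\eps)}$, or
\item $F\cap D_Q$ contains a continuum $A$ with $\osc_{\Psi_w}A>2^{-k(1/2+2\eps)}$.
\end{enumerate}
On squares of the first kind, $u_w^{2\beta}\leq C2^{-k(1+2\eps)}$. By Lemma~\ref{lem:volume}, there are at most $C2^{k(1-\eps)}$ of them. Among the squares of the second kind, a definite proportion have pairwise disjoint discs $D_Q$. By Proposition~\ref{prop:variation}, there are again at most $C2^{k(1-\eps)}$ of them. So, by~\eqref{eqn:frostman}, the exceptional squares of side $2^{-k}$ have total measure at most $C2^{-\eps k}$. For large $k_0$, the set $F'$ of points of $F$ that lie in no exceptional square with $k\geq k_0$ thus has positive measure.

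Let $z\in F'$, let $k$ be large and $B$-regular, and put $Q=Q_k(z)$. The component of $F\cap\overline{D(z_Q,4\cdot2^{-k})}$ containing $z$ reaches the boundary of this disc. Let $\Gamma\subset\overline{\D_{1/2}}$ be this component in the coordinate $\zeta$. By~\eqref{eqn:scaling},
\[ \osc_{\psi_Q}\Gamma\leq|b|^{-n(Q)}2^{-k(1/2+2\eps)}\leq2^{-\eps k}. \]
Also $G^+\circ\psi_Q=d^{-n(Q)}r\to0$. Along any sequence of pairs $(z,k)$ with $k\to\infty$, we may pass to limits of the maps $\psi_Q$ and the continua $\Gamma$. So every limit of the points $f^{-n_k(z)}(\Psi_w(z))$ lies in $Y_B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
Replace $m$ by its normalised restriction to $F'$; then~\eqref{eqn:frostman} still holds. We choose constants in the following order. First take $B$ with $8^{C_1/B}\leq2^{1/8}$, and put $V=V(B)$ and $Y=Y_B$. Next take an integer $\ell$ with $(8V)^{1/\ell}\leq2^{1/8}$, and let $\delta$ be given by Observation~\ref{obs:valence} for $\eta=2^{-\ell-4}$. Finally take $\tau>0$ with $(8^{4C_2}e^2)^{\tau C_1}\leq2^{1/8}$.

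Suppose that every ergodic measure charging $Y$ has entropy zero. We show that half of $m$ is then carried by too few squares. Put $N=C_1k$, and let $\mu$ be the weak limit of the measures
\[ \mu_N=\frac1N\sum_{0\leq n<N}(f^{-n}\circ\Psi_w)_*m \]
along a sequence of $k$ tending to infinity. From now on, $k$ is a large member of this sequence. The measure $\mu$ is invariant and supported in $K$. By the ergodic decomposition, its restriction to $Y^*=\bigcup_{j\in\Z}f^j(Y)$ has entropy zero.

Apply this to a finite partition of $K$ into sets of diameter less than $\delta$. For large $T$, we find a set $E\subset K$ with at most $e^{\tau T}$ points such that the open sets
\[ O_p=\{q\colon|f^{-i}(q)-f^{-i}(p)|<\delta\text{ for }0\leq i<T\},\qquad p\in E, \]
cover $Y^*$ up to $\mu$-measure less than $\tau$. Fix such a $T$, with $e^{\tau T}+2\leq e^{3\tau T/2}$. As $Y$ is closed, there is $\delta'>0$ such that the open set
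\[ O_\infty=\{q\colon\dist(f^{-i}(q),Y)>\delta'\text{ for }0\leq i<T\} \]
covers $K\setminus Y^*$ up to $\mu$-measure less than $\tau$. The union $O$ of all these open sets satisfies $\mu_N(O)>1-2\tau$.

So there is a set $F_k\subset F'$ with $m(F_k)\geq1/2$ such that, for $z\in F_k$, at most $4\tau N$ of the points $f^{-n}(\Psi_w(z))$ with $0\leq n<N$ lie outside $O$. For each $z\in F_k$, choose a residue class modulo $T$ that contains at most $4\tau N/T$ of these times. Each time $n<N$ in this class starts a \emph{window} $[n,n+T)$. Label the window by an index $p\in E\cup\{\infty\}$ with $f^{-n}(\Psi_w(z))\in O_p$, or as \emph{bad} if there is none. The residue class and the labels form the \emph{code} of $z$. There are at most $T(e^{\tau T}+2)^{N/T+1}\leq e^{2\tau N}$ codes.

Fix $k_1$, independent of $k$, such that $n_j(z)\geq T$ for all $j\geq k_1$, and such that the distance in Lemma~\ref{lem:approach} is at most $\delta'$ from scale $k_1$ on. Given a code, we count the possible squares $Q_k(z)$. We start with $j=k_1$ and, as long as $j<k$, make one of two moves.
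\begin{itemize}
\item If $j$ is $B$-regular for $z$ and $n_j(z)$ is not in a bad window, then we \emph{jump} to $j+\ell$. By the choice of $k_1$, the label of the window containing $n_j(z)$ belongs to $E$. So $Q_j(z)$ and the code determine a ball of radius $\delta$ that contains $f^{-n_j(z)}(\Psi_w(z))$. By Observation~\ref{obs:valence}, $z$ lies in one of $V$ known discs of diameter $2^{-j-\ell}$. This leaves at most $4V$ possibilities for $Q_{j+\ell}(z)$.
\item Otherwise we \emph{step} to $j+1$, with at most four possibilities for $Q_{j+1}(z)$.
\end{itemize}
There are at most $k/\ell+1$ jumps. By~\eqref{eqn:times}, a window contains $n_j(z)$ for at most $C_2T$ values of $j$. So there are at most $C_1k/B+4C_2\tau N$ steps. We allow a factor $2$ per move to record its type, and a factor $k^2$ for the numbers of steps and jumps. Then $F_k$ meets at most
\[ Ck^2\,e^{2\tau N}\,8^{C_1k/B+4C_2\tau N}\,(8V)^{k/\ell+1}\leq Ck^2\,2^{3k/8} \]
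squares of side $2^{-k}$. By~\eqref{eqn:frostman}, $m(F_k)\to0$. This is a contradiction.
\end{proof}

\section{Measures of positive entropy}\label{sec:entropy}
\begin{thm}[Continua of zero action carry no entropy]\label{thm:entropy}
If $\nu$ is an ergodic invariant probability measure on $K$ of positive entropy, then $\nu(Y_B)=0$ for every $B$.
\end{thm}

Fix such a measure $\nu$. By Ruelle's inequality, it has one positive and one negative Lyapunov exponent. We use Pesin theory; see \cite[\S2]{BLS} for this setting. Up to measure zero, $K$ is a countable union of compact \emph{Pesin blocks}. On each of these, the local stable and unstable manifolds are holomorphic discs of uniform size, which vary continuously and are uniformly transverse.

We also use the results of Ledrappier and Young \cite{LY}, in the following form. There are $\delta_s,\delta_u\in(0,2]$ such that, almost everywhere, the conditional measures of $\nu$ on stable and unstable manifolds have pointwise dimensions $\delta_s$ and $\delta_u$, and the upper pointwise dimension of $\nu$ is at most $\delta_s+\delta_u$.

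\begin{lem}[Discs in $K^+$ are stable]\label{lem:stable}
For $\nu$-almost every $p$, each holomorphic map $\psi\colon\D\to K^+$ with $\psi(a)=p$ takes a neighbourhood of $a$ into the local stable manifold of $p$.
\end{lem}
\begin{proof}
Let $p$ be a Lyapunov regular point that lies in a Pesin block and returns to it infinitely often. For $q$ in the block, let $\chi_q$ be a holomorphic defining function of the local stable manifold, with $\|d\chi_q(q)\|=1$. These can be taken uniformly bounded on balls of uniform radius. At a return time $n$, we have $\chi_{f^n(p)}\circ f^n=g_n\chi_p$ near $p$, with $g_n$ holomorphic. Differentiating in the unstable direction shows that $|g_n(p)|\to\infty$.

The maps $f^n\circ\psi$ are locally bounded, and hence equicontinuous. So the functions $\chi_{f^n(p)}\circ f^n\circ\psi$ are defined and bounded on a fixed neighbourhood of $a$. If $\chi_p\circ\psi$ vanished at $a$ to finite order $j$, then their $j$-th derivatives at $a$ would be a fixed non-zero multiple of $g_n(p)$. This contradicts the Cauchy estimates.
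\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Suppose that $\nu(Y_B)>0$. We choose affine coordinates $(\zeta_1,\zeta_2)$, and a compact set $\Lambda_0\subset Y_B\cap\D_{1/10}^2$ of positive measure in a Pesin block, as follows. Through each $p\in\Lambda_0$ pass the \emph{plaques}
\[ W^s_p=\{\zeta_1=g^s_p(\zeta_2)\},\qquad W^u_p=\{\zeta_2=g^u_p(\zeta_1)\} \]
of its stable and unstable manifolds, where $g^s_p,g^u_p\colon\D\to\D_{1/10}$ have derivative at most $1/10$ in modulus. Plaques of the same type are equal or disjoint. A stable and an unstable plaque meet in exactly one point, which lies in $K$. We measure distances in these coordinates.

By Lemma~\ref{lem:stable}, almost every $p\in\Lambda_0$ belongs to a non-degenerate continuum $\Gamma_p\subset W^s_p\cap K^-\cap\{|\zeta_2|\leq1/2\}$ such that the action along $W^s_p$ between any two points of $\Gamma_p$ is zero. Having such a continuum of diameter at least $1/j$ is a closed condition on $p$. Shrinking $\Lambda_0$, we may therefore assume that all $p\in\Lambda_0$ have such continua, with diameters bounded below.

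Throughout, $\rho>0$ is sufficiently small.

\begin{claimone}
For each stable plaque $W$, the set $\Lambda_0\cap W$ is the union of at most $C\log^2(1/\rho)$ Borel sets, on each of which the action along $W$ oscillates by at most $\rho$.
\end{claimone}
\begin{proof}
Identify $W$ with $\D$ by $\zeta_2$. Write $I_W$ for the action along $W$, and put $u=G^-|_W$ and $t=\rho^{2/\beta}$. Fix $s\leq1/20$ such that every $\Gamma_p$ has diameter greater than $10s$ in this coordinate. It suffices to treat the points of $\Lambda_0\cap W$ in one disc $D(z_0,s)$, where $|z_0|\leq1/10$.

For each such $p$, a subcontinuum $A_p$ of $\Gamma_p$ crosses the annulus $\{s<|z-z_0|<5s\}$. Choose $a_p\in A_p$ with $|a_p-z_0|=3s$. Let $D_p$ be the largest closed disc about $a_p$, of radius at most $s$, on which $u\leq t$. By H\"older continuity, $u<2t$ on the concentric disc whose radius is larger by $ct^{1/\alpha}$. So a radius of $D_p$ has hyperbolic length at most $C\log(1/t)$ in the component of $\{u<2t\}$ that contains it. If $A_p\cup D_p$ meets $A_q\cup D_q$, then Lemma~\ref{lem:action} therefore gives
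\[ |I_W(p,q)|=|I_W(a_p,a_q)|\leq Ct^\beta\log(1/t)\leq\rho/2. \]

Now take a family of points $p$ such that $|I_W|>\rho/2$ between any two of them. Their sets $A_p\cup D_p$ are disjoint. At most $25$ of the discs have radius $s$, and we discard these points. For each remaining $p$, we have $u=t$ at some point of $\partial D_p$, and the channel containing this point borders $A_p$. By Lemma~\ref{lem:channels}~\ref{item:count}, applied to a fixed multiple of $u$, the family has at most $C\log^2(1/\rho)$ members. Choosing a maximal family proves the claim.
\end{proof}

Fix $\eps>0$ with
\begin{equation}\label{eqn:eps}
50\eps/\delta_u+80\eps/\delta_s<\alpha'/2.
\end{equation}
Restrict $\nu$ to the union of the stable plaques and disintegrate it along them, and do the same for the unstable plaques. Write $\nu_W$ for the conditional probability measure on a plaque $W$. There is a compact set $\Lambda_1\subset\Lambda_0$, of positive measure and arbitrarily small diameter, such that
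\begin{equation}\label{eqn:dimension}
\nu_{W^s_p}(B(p,s))\leq s^{\delta_s-\eps},\qquad \nu_{W^u_p}(B(p,s))\leq s^{\delta_u-\eps},\qquad \nu(B(p,s))\geq s^{\delta_s+\delta_u+\eps}
\end{equation}
for all $p\in\Lambda_1$ and all $s$ below a fixed threshold. Here $B(p,s)$ is the closed ball. Choose a compact set $\Lambda\subset\Lambda_1$ of positive measure such that $\nu_{W^u_p}(\Lambda_1)\geq c$ for all $p\in\Lambda$.

If $\Delta$ is the difference of the functions defining two disjoint plaques of the same type, then $\log\Delta$ maps $\D$ into the left half-plane. By the Schwarz lemma,
\begin{equation}\label{eqn:harnack}
|\log\Delta(a)-\log\Delta(a')|\leq C|a-a'|\log\frac1{|\Delta(a)|}\qquad(a,a'\in\D_{1/2}).
\end{equation}

\begin{claimtwo}
If $\diam\Lambda_1$ was chosen small enough, then $\Lambda$ can be partitioned into at most $\rho^{-\delta_s-3\eps}$ Borel sets, called \emph{rows}, with the following property. If $p$ and $q$ lie in the same row, then the point $W^u_p\cap W^s_q$ is within $2\rho^{1-\eps}$ of $q$.
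\end{claimtwo}
\begin{proof}
Let $p_1,\dots,p_n\in\Lambda$ be such that the sets $\Lambda_1\cap W^u_{p_i}$ are more than $2\rho$ apart. By~\eqref{eqn:dimension}, each of these sets contains at least $c\rho^{-\delta_u+\eps}$ points that are more than $2\rho$ apart. The balls of radius $\rho$ about all these points are disjoint, and each has measure at least $\rho^{\delta_s+\delta_u+\eps}$. So $n\leq\rho^{-\delta_s-3\eps}$.

Take such a family to be maximal. For each $p\in\Lambda$, there is then $i$ such that $|g^u_p-g^u_{p_i}|\leq3\rho$ at some point of the projection $\zeta_1(\Lambda_1)$. If $\diam\Lambda_1$ is small in terms of $\eps$, then~\eqref{eqn:harnack} gives $|g^u_p-g^u_{p_i}|\leq\rho^{1-\eps}/2$ on all of $\zeta_1(\Lambda_1)$. Assign $p$ to the first row $i$ for which this holds. The claim follows from the bound on the slopes of the plaques.
\end{proof}

In particular, a row meets a stable plaque $W$ in a set of diameter at most $2\rho^{1-\eps}$. By~\eqref{eqn:dimension}, this set has $\nu_W$-measure at most $\rho^{\delta_s-4\eps}$.

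Choose $o=(o_1,o_2)\in\Lambda$ such that $\Lambda'=\Lambda\cap B(o,\rho^\eps)$ has measure at least $2\rho^{5\eps}$. This is possible because $\Lambda$ is covered by $C\rho^{-4\eps}$ such balls. By the distance between two stable plaques, we mean their distance on the line $\zeta_2=o_2$. Put
\[ s_1=\rho^{50\eps/\delta_u},\qquad s_2=\rho^{80\eps/\delta_s}. \]

\begin{claimthree}
There are stable plaques $W$ and $W'$ at distance at least $s_1$, and points $p,q\in\Lambda'\cap W$ and $p',q'\in\Lambda'\cap W'$, such that $p'$ lies in the row of $p$, $q'$ lies in the row of $q$, and
\[ |p-q|\geq s_2,\qquad|I_W(p,q)|\leq\rho,\qquad|I_{W'}(p',q')|\leq\rho. \]
\end{claimthree}
\begin{proof}
Call a stable plaque $W$ \emph{rich} if $\nu_W(\Lambda')\geq\rho^{5\eps}$. The rich plaques carry a part of $\Lambda'$ of measure at least $\rho^{5\eps}$. Now consider the points of $\Lambda'$ whose stable plaque is within distance $s_1$ of a given one. By~\eqref{eqn:harnack}, they meet each unstable plaque in a set of diameter at most $5s_1$. By~\eqref{eqn:dimension}, their measure is at most $(5s_1)^{\delta_u/2}\leq5\rho^{25\eps}$. We can therefore choose $\lceil2\rho^{-14\eps}\rceil$ rich plaques that are pairwise more than $s_1$ apart.

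For each of these plaques $W$, Claim~1 gives a set $E_W\subset\Lambda'\cap W$ with $\nu_W(E_W)\geq\rho^{6\eps}$ on which the action oscillates by at most $\rho$. Call a row \emph{heavy} for $W$ if its intersection with $E_W$ has $\nu_W$-measure at least $\rho^{\delta_s+10\eps}$. The other rows together carry at most $\rho^{7\eps}$ of $E_W$. So at least $\rho^{-\delta_s+11\eps}$ rows are heavy for $W$. This is $\rho^{14\eps}$ times the bound for the number of rows in Claim~2.

By inclusion and exclusion, two of the chosen plaques, $W$ and $W'$, have at least $\frac15\rho^{28\eps}\rho^{-\delta_s-3\eps}$ heavy rows in common. These rows carry a part of $E_W$ of $\nu_W$-measure at least $\frac15\rho^{35\eps}$. A ball of radius $s_2$ about a point of $E_W$ has $\nu_W$-measure at most $\rho^{40\eps}$. So this part contains points $p$ and $q$ with $|p-q|\geq s_2$. Choose $p',q'\in E_{W'}$ in their rows.
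\end{proof}

Let $\tilde p=W^u_p\cap W'$ and $\tilde q=W^u_q\cap W'$. Consider the closed path $\gamma$ that runs through $p,q,\tilde q,\tilde p$ along the plaques $W$, $W^u_q$, $W'$ and $W^u_p$. The unstable plaques lie in $K^-$, so they contribute no action. By Claim~2, the points $\tilde p$ and $\tilde q$ are within $2\rho^{1-\eps}$ of $p'$ and $q'$. As $\sigma$ is $\alpha'$-H\"older on $K$, it follows that
\begin{equation}\label{eqn:small}
\Bigl|\oint_\gamma x\,dy\Bigr|=|I_W(p,q)-I_{W'}(\tilde p,\tilde q)|\leq C\rho^{\alpha'/2}.
\end{equation}

We now compute this integral as an area. Put $\Delta_1=g^s_{p'}-g^s_p$ and $\Delta_2=g^u_q-g^u_p$. For $(t_1,t_2)\in[0,1]^2$, the graphs
\[ \zeta_1=(g^s_p+t_1\Delta_1)(\zeta_2)\qquad\text{and}\qquad\zeta_2=(g^u_p+t_2\Delta_2)(\zeta_1) \]
meet in one point, which is within $C\rho^\eps$ of $o$. These points form a surface, and we may take its boundary as $\gamma$. If $c_1$ and $c_2$ are the slopes of the two graphs, then differentiating their equations gives
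\[ d\zeta_1\wedge d\zeta_2=\frac{\Delta_1(\zeta_2)\,\Delta_2(\zeta_1)}{1-c_1c_2}\,dt_1\wedge dt_2,\qquad|c_1c_2|\leq\frac1{100}. \]
We have $|\Delta_1(o_2)|\geq s_1$ and $|\Delta_2(\zeta_1(q))|\geq s_2/2$. By~\eqref{eqn:harnack}, on our surface $\Delta_1$ and $\Delta_2$ differ from these two values by factors that tend to one uniformly as $\rho\to0$. Since $dx\wedge dy$ is a non-zero constant multiple of $d\zeta_1\wedge d\zeta_2$, Stokes' theorem gives
\[ \Bigl|\oint_\gamma x\,dy\Bigr|\geq c\,s_1s_2. \]
By~\eqref{eqn:eps}, this contradicts~\eqref{eqn:small} when $\rho$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{thm:measure} and~\ref{thm:entropy}, the continuous map $\Phi$ is injective. It is proper, since $K^-\cap\{t_1\leq G^+\leq t_2\}$ is compact for $0<t_1<t_2$. So its image is closed. The image also contains a leaf of $\Sigma$, and the leaves of $\Sigma$ are dense. Thus $\Phi$ is a proper continuous bijection between locally compact Hausdorff spaces, and hence a homeomorphism.
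\end{proof}

\end{document}
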